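\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rgr}{rgr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dens}{dens}

\title[FIXED PRICE FOR KLEINIAN GROUPS]{FIXED PRICE FOR KLEINIAN GROUPS OF INFINITE COVOLUME}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated torsion free Kleinian group of infinite covolume has fixed price if and only if it does not contain the fundamental group of a finite volume hyperbolic 3-manifold with non-empty compact totally geodesic boundary. If it contains such a group, its Bernoulli shift has cost greater than $1-\chi$, although it has a co-final tower of normal subgroups with rank gradient $-\chi$.
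\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $G$ be a finitely generated group and let $\rk(G)$ be the least number of elements that generate it. A descending sequence $\{G_j\}$ of finite index subgroups with trivial intersection is a \textit{co-final tower}. Its \textit{rank gradient} (\cite{La}) is
$$\rgr(G,\{G_j\})=\lim_{j\to\infty}\frac{\rk(G_j)-1}{[G:G_j]}.$$
The measurable counterpart of rank is cost (\cite{Ga}). Suppose that $G$ acts on a standard probability space, preserving the measure and essentially freely; we simply call this a \textit{free action}. Its \textit{cost} is the infimum of half the average degree over all measurable graphs whose components are the orbits. The group has \textit{fixed price} if all of its free actions have the same cost. Ab\'ert and Nikolov (\cite{AN}) showed that a co-final tower of normal subgroups gives a free action of cost $1+\rgr(G,\{G_j\})$. So in a group with fixed price all such towers have the same rank gradient.

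Here is some of what is known.
\begin{itemize}
\item[(1)] Free groups, surface groups and amenable groups have fixed price (\cite{Ga}).
\item[(2)] So do higher rank lattices (\cite{FMW}) and products of two infinite groups (\cite{Kh}).
\item[(3)] The Bernoulli shift $[0,1]^G$ has the largest cost among the free actions of $G$ (\cite{AW}).
\item[(4)] A group without fixed price was recently announced in \cite{Op}. It is an amalgam of a free group with a direct product. It has free actions with cost arbitrarily close to $1$, while its Bernoulli shift has cost greater than $1$.
\end{itemize}
Kleinian groups have been a test case since \cite{AN}. Gir\~ao (\cite{Gi}) found lattices having both a co-final tower with positive rank gradient and one with zero rank gradient. The first of these towers is not normal, and he offered it as evidence that the rank gradient may depend on the tower in the normal case as well. This note is motivated by the problem behind his examples.

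\begin{question}\label{which}
Which Kleinian groups have fixed price?
\end{question}

We answer this for torsion free groups of infinite covolume. Call a group \textit{acylindrical} if it is isomorphic to the fundamental group of an orientable finite volume hyperbolic 3-manifold with non-empty compact totally geodesic boundary. Write $\chi(G)$ for the Euler characteristic.

\begin{mainthm}
Let $G$ be a non-trivial finitely generated torsion free Kleinian group of infinite covolume. Then $G$ has fixed price if and only if it has no acylindrical subgroup. More precisely:
\begin{itemize}
\item[(1)] If $G$ has no acylindrical subgroup, every free action has cost $1-\chi(G)$, and every co-final tower of normal subgroups has rank gradient $-\chi(G)$.
\item[(2)] Otherwise the Bernoulli shift has cost greater than $1-\chi(G)$, while some co-final tower of normal subgroups has rank gradient $-\chi(G)$.
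\end{itemize}
\end{mainthm}

The new content is the strict inequality in (2). The rest follows quickly from work of Gaboriau (\cite{Ga}) and of Kielak and Linton (\cite{KL}). The inequality differs in kind from that of \cite{Op}. For an acylindrical group every free action already has cost at least $1-\chi(G)>1$, so a nearly optimal graph branches with positive density, and an estimate that loses a constant factor is of no use.

The idea of the proof is as follows. Let $M$ have geodesic boundary, and suppose that the Bernoulli shift of $\pi_1(M)$ has cost $1-\chi(M)$. Then a large finite cover $M'$ contains a generating graph, built by a local rule, whose rank $r$ is barely more than $-\chi(M')$. We thicken this graph by convex hulls until it meets all but a small proportion of the geodesic arcs joining $\partial M'$ to itself, and we drill out some of the arcs that remain. In the drilled manifold the thickened graph is enclosed by a surface of area at most $4\pi r$, which is barely more than the area of $\partial M'$. Crofton's formula then forces the surface to enclose almost all of $M'$. Hence the graph carries many meridians of the drilled arcs, in addition to the homology of $M'$, and its rank is too small for that.

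Several ingredients are borrowed. The enclosing surface is a variant of the shrinkwrapping of Calegari and Gabai (\cite{CG}), in the form given by Soma (\cite{So}), combined with Shefel's theory of two-convex sets (see \cite{AKP}). The use of Crofton's formula comes from the study of opaque sets in the plane (\cite{Jo}, \cite{KMOP}). To keep the drilled arcs apart we use Fr\k{a}czyk's theorem on sparse factors of iid (\cite{Fr}), which he proposed as a tool for bounding cost from below.

Section 2 fixes notation. In section 3 we prove Theorem \ref{main} from three claims, which are established in sections 4, 5 and 6. Section 7 says what the argument does not give.

\section{SET UP}

We need two facts about cost, both from \cite{Ga}.
\begin{itemize}
\item[(C1)] Restricting an orbit relation of cost $c$ to a set of measure $\theta$ that meets almost every orbit gives a relation of cost $c-1+\theta$, for the unnormalized measure.
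\item[(C2)] Fix a free action of $G$, and for $H<G$ let $c(H)$ be the cost of its restriction to $H$. Let $E$ be amenable and $G_1,G_2$ finitely generated. If $G=G_1*_EG_2$ then $c(G)=c(G_1)+c(G_2)-c(E)$, and if $G=G_1*_E$ then $c(G)=c(G_1)+1-c(E)$. Moreover $c(\{1\})=0$ and $c(\mathbb Z)=1$.
\end{itemize}

Except in the statement and proof of Theorem \ref{main} and in section 7, $M$ is an orientable finite volume hyperbolic 3-manifold with non-empty compact totally geodesic boundary, $G=\pi_1(M)$, and $S$ is a finite symmetric generating set of $G$. We put $b=-\chi(M)$, so that $\area(\partial M)=4\pi b$. Area is two-dimensional Hausdorff measure, and homology has rational coefficients.

The universal cover of $M$ is the convex hull $C\subset\mathbb H^3$ of the limit set of $G$. The components of $\partial C$ are planes, which we call \textit{walls}. They bound disjoint discs at infinity whose union has full measure, and every neighborhood of a limit point contains infinitely many of these discs. Since $\partial M$ is compact, we may fix $0<s\leq 1/2$ such that distinct walls are more than $4s$ apart. We also fix a bounded Borel fundamental domain $D$ for the action of $G$ on $\partial C$.

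A \textit{chord} is an oriented geodesic segment in $C$ joining two distinct walls, or the image of one in a cover of $M$. The distance from the initial wall increases along a chord. The \textit{foot} of the chord is the projection to that wall of the point where this distance equals $s$.

Let $\mu$ be the Liouville measure on chords, normalized so that the chords starting in a subset of $\partial C$ have measure equal to its area. The chords with foot in $D$ then have measure $4\pi b$. For a rectifiable set $\Sigma\subset C$ with unit normal $\nu$ and a Borel function $f\geq0$, Crofton's formula reads
$$\int\sum_{y\in\ell\cap\Sigma}f(y,\ell)\,d\mu(\ell)=\frac1\pi\int_\Sigma\int_{S^2}f(y,\ell_{y,v})\,|\langle v,\nu\rangle|\,dv\,dy,$$
where $\ell_{y,v}$ is the chord through $y$ in the direction $v$. In particular $\int\#(\ell\cap\Sigma)\,d\mu=2\area(\Sigma)$. Santal\'o's formula says that $\int\operatorname{length}(\ell\cap V)\,d\mu=4\vol(V)$ for $V\subset C$. See \cite{Sa}.

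By \cite[Theorem 1.2]{LLR} there are finite index normal subgroups $G_j$ such that the Cayley graphs of $G/G_j$ with respect to $S$ are expanders. They are congruence kernels for distinct primes, so each $g\neq1$ lies in only finitely many of them. We fix this family, which need not be nested, and write
$$M_j=G_j\backslash C,\qquad n=[G:G_j],\qquad Z_j=\{x\in M_j: s\leq d(x,\partial M_j)\leq 2s\}.$$

A \textit{configuration} in $M_j$ is a triple $(\Gamma,X,T)$ of the following kind.
\begin{itemize}
\item[(i)] $\Gamma$ is a finite connected graph mapped into the interior of $M_j$ with geodesic edges, and $\pi_1(\Gamma)\to\pi_1(M_j)$ is onto. At each vertex, every closed hemisphere of directions contains the direction of an edge.
\item[(ii)] $X$ is the image of finitely many \textit{hulls}. A hull is the convex hull in $C$ of a finite connected subgraph of the lift of $\Gamma$, and is required to have non-empty interior.
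\item[(iii)] $T$ is a finite union of disjoint embedded chords which miss $\Gamma$ and $X$.
\end{itemize}
The \textit{rank} of $\Gamma$ is that of $\pi_1(\Gamma)$.

By a \textit{triangle} in $M_j$ we mean a 1-Lipschitz image of a compact, possibly degenerate, geodesic triangle in $\mathbb H^2$. Its area is at most $\pi$. If $\Sigma$ is a finite union of triangles, a \textit{region enclosed by $\Sigma\cup T$} is a union of components of $M_j\setminus(\Sigma\cup T)$ which does not meet $\partial M_j$.

\section{MAIN THEOREM}

\begin{theorem}\label{main}
Let $G$ be a non-trivial finitely generated torsion free Kleinian group of infinite covolume. Then $G$ has fixed price if and only if it has no acylindrical subgroup. More precisely:
\begin{itemize}
\item[(1)] If $G$ has no acylindrical subgroup, every free action has cost $1-\chi(G)$, and every co-final tower of normal subgroups has rank gradient $-\chi(G)$.
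\item[(2)] Otherwise the Bernoulli shift has cost greater than $1-\chi(G)$, while some co-final tower of normal subgroups has rank gradient $-\chi(G)$.
\end{itemize}
\end{theorem}

The essential case is the following.

\begin{theorem}\label{acyl}
The Bernoulli shift of an acylindrical group $G$ has cost greater than $1-\chi(G)$.
\end{theorem}

\begin{proof}
We use three claims, proved in sections 4, 5 and 6 respectively.

\begin{claim}\label{wrap}
Let $(\Gamma,X,T)$ be a configuration in $M_j$, with $\Gamma$ of rank $r$. There are a union $\Sigma$ of at most $4r$ triangles and a region $U$ enclosed by $\Sigma\cup T$ such that
\begin{itemize}
\item[(a)] the interior of each hull maps into $U\cup\Sigma$;
\item[(b)] the class in $H_1(M_j\setminus T)$ of any loop in $U$ lies in the image of $H_1(\Gamma)$.
\end{itemize}
\end{claim}

\begin{claim}\label{crofton}
There is a constant $A$ such that the following holds for all $j$ and all $\delta>0$. Let $\Sigma\subset M_j$ be a union of at most $8bn$ triangles, $T$ a finite union of chords, and $U$ a region enclosed by $\Sigma\cup T$. If $\area(\Sigma)\leq(4\pi b+\delta)n$ and the chords missing $U$ have measure at most $3\delta n$, then
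$$\area(\Sigma\cap Z_j)+\vol(Z_j\setminus U)\leq A\delta n.$$
\end{claim}

\begin{claim}\label{chords}
Suppose that the Bernoulli shift of $G$ has cost at most $1+b$, and let $A'>0$. There are $\delta,L_1>0$ and $R_1\geq 2$ such that, for every $\theta>0$ and all large $j$, there exist $R\in[2,R_1]$ and a configuration $(\Gamma,X,T)$ in $M_j$ for which
\begin{itemize}
\item[(a)] $\Gamma$ has rank at most $(b+\theta)n$;
\item[(b)] the chords missing $X$ have measure at most $3\delta n$;
\item[(c)] $T$ consists of at least $A'\delta n/(R-1)$ chords of length at most $L_1$, whose feet are more than $2R$ apart in $\partial M_j$.
\end{itemize}
\end{claim}

Suppose that the cost is at most $1+b$. Apply Claim \ref{chords} with $A'=2A/s$, with $\theta\leq\min\{b,\delta/4\pi\}$, and with $j$ large. Let $\ell_1,\dots,\ell_N$ be the chords of $T$, and take $\Sigma$ and $U$ from Claim \ref{wrap}. Almost every chord that meets $X$ meets the interior of a hull and has finite intersection with $\Sigma$, so it meets $U$. Also $\area(\Sigma)\leq4\pi(b+\theta)n$. Thus Claim \ref{crofton} applies.

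For $1<\rho<R$ and $s<h<2s$, let $\Delta_i(\rho,h)$ be the disc formed by the points at distance $h$ from $\partial M_j$ whose projection to $\partial M_j$ is within $\rho$ of the foot of $\ell_i$. For large $j$ these discs are embedded, and discs with different indices $i$ are disjoint.

Suppose that none of the circles $\partial\Delta_i(\rho,h)$ lies in $U$. Then almost every one of them meets $\Sigma$ or is disjoint from $U$. The coordinates $(\rho,h)$ define a 1-Lipschitz map to the plane, and each circle has length at least $1$. So the union of these circles contributes at least $s(R-1)$ to $\area(\Sigma\cap Z_j)+\vol(Z_j\setminus U)$. By Claim \ref{crofton} this happens for at most
$$\frac{A\delta n}{s(R-1)}\leq\frac N2$$
indices $i$. For each of the other indices choose a disc $\Delta_i$ with $\partial\Delta_i\subset U$.

At arclength $t$ along a chord, the distance $h$ from the initial wall satisfies $\sinh h=\sin\alpha\,\sinh t$, where $\alpha$ is the initial angle. Hence the part with $s\leq h\leq2s$ has length at most $\log(2\cosh s)<1$. So a lift of $\ell_i$ crosses the corresponding lift of $\Delta_i$ exactly once. For large $j$ no other lift of $\ell_i$ meets that disc, and $\Delta_i\cdot\ell_i=\pm1$. Moreover each chord of $T$ meets at most $k$ of the discs, where $k$ depends only on $M$, $L_1$ and $R_1$. The matrix $(\Delta_i\cdot\ell_m)$ therefore has at least $N/2$ non-zero rows and at most $k$ non-zero entries in each column. Its rank is at least $N/2k$.

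The rows of this matrix are the classes of the discs in $H_2(M_j,M_j\setminus T)=\mathbb Q^N$. Consider the exact sequence
$$H_2(M_j)\longrightarrow\mathbb Q^N\longrightarrow H_1(M_j\setminus T)\longrightarrow H_1(M_j).$$
The circles $\partial\Delta_i$ span a subspace of dimension at least $N/2k-b_2(M_j)$ in the kernel of the last map. The image of $H_1(\Gamma)$ contains this subspace by Claim \ref{wrap}(b), and it maps onto $H_1(M_j)$. Since $b_1(M_j)-b_2(M_j)=1+bn$, we get
$$(b+\theta)n\geq b_1(\Gamma)\geq bn+\frac N{2k}\geq\Big(b+\frac{A'\delta}{2kR_1}\Big)n.$$
The constants on the right do not depend on $\theta$, so this is false for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The manifold $\mathbb H^3/G$ is the interior of a compact orientable irreducible atoroidal 3-manifold with non-empty boundary. Cut it repeatedly as follows. A piece $P$ with compressible boundary is cut along an essential disc. A piece with incompressible boundary is cut along an essential annulus, if it has one. The pieces remain irreducible and atoroidal, and their groups inject in $G$.

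This process stops. Let $h(P)$ be the largest number of disjoint, pairwise non-parallel, closed orientable incompressible surfaces in $P$, which is finite by the theorem of Kneser and Haken. Cutting along a disc gives pieces with smaller $-\chi$. Cutting along an annulus gives pieces $P'$ with $-\chi(P')\leq-\chi(P)$ and $h(P')<h(P)$. Indeed, a maximal family in $P'$ stays non-parallel in $P$, and none of its members is parallel to a component of $\partial P$ meeting the annulus, since the annulus is essential.

By Thurston's hyperbolization theorem, a final piece is a ball, or has acylindrical group, or has a group isomorphic to a lattice. The last case cannot occur inside a Kleinian group of infinite covolume. An acylindrical group does not split over a trivial or cyclic subgroup (\cite{MS}), so an acylindrical subgroup of $G$ is conjugate into the group of a final piece. Thus $G$ has no acylindrical subgroup exactly when all final pieces are balls.

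Fix a free action of $G$ and put $\varepsilon(H)=c(H)-1+\chi(H)$. This vanishes when $H$ is trivial or cyclic. By (C2), $\varepsilon(G)$ is the sum of $\varepsilon$ over the groups of the final pieces. Together with \cite{AN} this proves (1). The restriction of the Bernoulli shift to a subgroup is isomorphic to the Bernoulli shift of that subgroup, so Theorem \ref{acyl} gives the inequality in (2).

It remains to find the tower in (2). By \cite[Theorem 1.1]{KL}, a finitely generated 3-manifold group of cohomological dimension less than $3$ has a finite index subgroup $G'$ that maps onto $\mathbb Z$ with free kernel. Since $G'$ is finitely presented, it is an HNN extension $B*_E$ with $B$ and $E$ finitely generated subgroups of this kernel (\cite{BS}). The preimage of $m\mathbb Z$ is generated by one element together with an amalgam of $m$ copies of $B$ over copies of $E$. This amalgam is free, with Euler characteristic $m\chi(G')+\chi(E)$. So the preimage has rank at most $-m\chi(G')+2-\chi(E)$. On the other hand, every finite index subgroup $H$ satisfies $\rk(H)\geq b_1(H)\geq1-\chi(H)$. Hence
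$$\inf_H\frac{\rk(H)-1}{[G:H]}=-\chi(G).$$
This ratio does not increase on passing to subgroups, and $G$ is residually finite. So a tower of normal subgroups that eventually enters every finite index subgroup is co-final and has rank gradient $-\chi(G)$.
\end{proof}

\section{ENCLOSING THE HULLS}

In this section we prove Claim \ref{wrap}. Let $N=\operatorname{int}(M_j)\setminus T$, and let $\widehat N\to N$ be the cover corresponding to the image of $\pi_1(\Gamma)$. The graph $\Gamma$ lifts to $\widehat N$. Each hull is contractible and is spanned by a connected subgraph, so it has a lift that agrees with the lift of $\Gamma$ on that subgraph. Let $\widehat X\subset\widehat N$ be the union of the lifted graph and the lifted hulls. It is a compact polyhedron.

\begin{lemma}\label{cat}
If $\Omega$ is a component of $\widehat N\setminus\widehat X$, then the metric completion of the universal cover of $\Omega$ is $\operatorname{CAT}(-1)$.
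\end{lemma}

\begin{proof}
Choose a locally finite geodesic triangulation of $M_j$ in which $T$, the image of $\Gamma$ and the images of the faces of the hulls are subcomplexes. It induces a cell structure on the completion of $\Omega$ in its path metric. Near a point $p$ added in the completion, this space is a hyperbolic cone on the completion of a surface $\Theta'$ which covers a polygonal domain $\Theta\subset S^2$.

The domain $\Theta$ contains no closed hemisphere. If $p$ lies over $\partial M_j$, then $\Theta$ lies in an open hemisphere. If $p$ lies over an interior point of $T$, then $\Theta$ omits two antipodal points. Otherwise $p$ lies over a point of $\widehat X$. That point is interior to a segment contained in $\widehat X$, or is a vertex of $\Gamma$, because the extreme points of the hulls are vertices. In both cases the directions pointing into $\widehat X$ meet every closed hemisphere.

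The completed universal cover of a domain in $S^2$ containing no closed hemisphere is $\operatorname{CAT}(1)$ (\cite[\S4.4]{AKP}), so the hyperbolic cone on it is $\operatorname{CAT}(-1)$ (\cite[II.3.14]{BH}). These cones, with the actions of the groups $\pi_1(\Theta')$, are the local developments of a complete complex of groups of curvature at most $-1$, whose fundamental group is $\pi_1(\Omega)$. By the developability theorem of Gromov and Haefliger, it is developable and its simply connected development is $\operatorname{CAT}(-1)$. See \cite[III.$\mathcal C$.4.17]{BH}, and \cite[III.$\mathcal G$.2.15]{BH} for the form without finiteness assumptions that is needed when $M$ has cusps. This development is the space in the statement.
\end{proof}

\begin{proof}[Proof of Claim \ref{wrap}]
A sphere in $N$ bounds a ball in $M_j$, and the ball misses $T$ because chords reach $\partial M_j$. So $N$ is the interior of a compact irreducible 3-manifold. Every cover of such a manifold with finitely generated fundamental group is tame (\cite[Theorem 9.2]{Ca}). Hence $\widehat N$ has a compact core $W$ containing $\widehat X$ in its interior. Since $W$ is aspherical and not contractible, $\partial W$ contains no sphere. The genera of its components add up to at most $b_1(W)\leq r$. So one-vertex triangulations of these components have at most $4r$ triangles in all.

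Each component of $\partial W$ lies in some $\Omega$ as in Lemma \ref{cat}. We straighten it equivariantly in the $\operatorname{CAT}(-1)$ space given there. The edges are replaced by geodesics. Each face is replaced by a 1-Lipschitz map of its comparison triangle, which exists by Reshetnyak's majorization theorem (\cite{Re}). The old and new maps are joined by the geodesic homotopy. This gives a homotopy of $\partial W$ in the completion of $\widehat N$ which never enters the interior of $\widehat X$. Let $\widehat\Sigma$ be the image of the final map, and $\Sigma$ its projection to $M_j$.

Adding the homotopy to $W$ gives a singular 3-chain with boundary in $\widehat\Sigma$. Its local degree $d$ is a locally constant function on $\widehat N\setminus\widehat\Sigma$. It equals $1$ on the interior of $\widehat X$, and it vanishes on any half-ball over $\partial M_j$ that misses $\widehat\Sigma$ and the preimage of $T$. Let $U$ be the set of points of $N\setminus\Sigma$ having a lift where $d\neq0$. Then $U$ is a region enclosed by $\Sigma\cup T$, and (a) holds.

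The lifts of a point of $N$ are uniformly separated and the chain has compact support. So the lifts of a point of $U$ where $d\neq0$ form a finite non-empty set. A loop in $U$ permutes this set, so a power of the loop lifts to a closed loop in $\widehat N$. This gives (b).
\end{proof}

\section{LOWER BOUNDS ON AREA}

We now prove Claim \ref{crofton}. Lift $\Sigma$, $T$ and $U$ to $C$, keeping their names. We ignore the null set of chords that meet $T$. For any other chord $\ell$, each component of $\ell\cap U$ is an open interval with both endpoints in $\Sigma$. Define the \textit{excess}
$$e(\ell)=\begin{cases}\#(\ell\cap\Sigma)-2&\text{if $\ell$ meets $U$,}\\ \#(\ell\cap\Sigma)+2&\text{otherwise.}\end{cases}$$
Then $e\geq0$ and $\#(\ell\cap\Sigma)\leq e(\ell)+2$. If $e(\ell)=0$, then $\ell\cap U$ is a single interval and $\ell\cap\Sigma$ consists of its endpoints. The chords of $M_j$ have total measure $4\pi bn$, so Crofton's formula and the hypotheses of Claim \ref{crofton} give
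\begin{equation}\label{total}
\int_{\text{chords of }M_j}e\,d\mu\leq 2\delta n+4\cdot3\delta n=14\delta n.
\end{equation}

We use the following local form of Crofton's formula.
\begin{itemize}
\item[$(*)$] Given a compact $K\subset C$ and $\alpha>0$, there are a compact set $\mathcal L$ of chords and $c>0$ with this property. Let $\Sigma'\subset K$ be rectifiable, and at each $y\in\Sigma'$ mark, measurably in $y$, a set of directions of solid angle at least $\alpha$. Then the number of points of $\ell\cap\Sigma'$ where the direction of $\ell$ is marked has integral at least $c\area(\Sigma')$ over $\mathcal L$.
\end{itemize}
To see this, note that almost every direction at any point of $C$ defines a chord, and that chords correspond to an open set of lines. By Dini's theorem we can choose $\mathcal L$ to omit a solid angle of at most $\alpha/2$ at each point of $K$.

\begin{lemma}\label{local}
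Given a compact $K\subset C$ and $a,\eta>0$, there are a compact set $\mathcal L$ of chords and $\kappa>0$ with the following property. Suppose that $\int_{\mathcal L}e\,d\mu<\kappa$ and that one of these holds:
\begin{itemize}
\item[(1)] $\vol(U\cap K)\geq a$;
\item[(2)] there is a 1-Lipschitz map $f$ from the disc $\Delta\subset\mathbb H^2$ of radius $1/a$ into $\Sigma$, whose image meets $K$ and has area at least $a$.
\end{itemize}
Then $\vol(K\setminus U)<\eta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $(\Sigma_i,T_i,U_i)$, all satisfying (1) or all satisfying (2), such that $\vol(K\setminus U_i)\geq\eta$ and $e_i\to0$ in $L^1$ on compact sets of chords. By $(*)$ the areas of the $\Sigma_i$ are locally bounded, and hence so are the perimeters of the $U_i$. Passing to a subsequence, we may assume that $1_{U_i}\to1_V$ almost everywhere for some set $V\subset C$, and that $e_i\to0$ almost everywhere. It suffices to show that $V$ has full measure in $C$.

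\smallskip
\textit{Step 1: Up to a null set, $V$ is open and convex.}
Almost every chord meets $V$ in an interval, up to a set of length zero. So in the Klein model $tx+(1-t)y\in V$ for almost every $(x,y,t)\in V\times V\times(0,1)$. For fixed $t$, the distribution of $tx+(1-t)y$ has a density which is a convolution of bounded functions. It is continuous, jointly in the point and in $t$, and it is positive at $tx_0+(1-t)y_0$ whenever $x_0,y_0$ are density points of $V$. Thus $V$ has full measure near each such point. Hence the density points of $V$ form an open convex set, and we replace $V$ by it.

\smallskip
\textit{Step 2: Let $Y\subset C$ be a compact neighborhood of a chord and $B$ a closed ball disjoint from $Y$. Suppose that there is $\alpha>0$ such that, for all large $i$ and all $y\in Y$, the lines through $y$ meeting $B\cap(\Sigma_i\cup U_i)$ fill a solid angle at least $\alpha$. Then $V$ meets every neighborhood of $Y$.}

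The chords contained in $Y$ have positive measure, and for large $i$ most of them meet $\Sigma_i$. So $\area(\Sigma_i\cap Y)$ is bounded below. Apply $(*)$ to $\Sigma_i\cap Y$, marking the directions in the hypothesis, and recall that $\#(\ell\cap\Sigma_i)\leq e_i(\ell)+2$. We find a set of chords, of measure bounded below, which have $e_i=0$ and meet both $\Sigma_i\cap Y$ and $B\cap(\Sigma_i\cup U_i)$. On such a chord the open segment between these two points lies in $U_i$. By Santal\'o's formula the volume of $U_i$ in any fixed neighborhood of $Y$ is bounded below.

\smallskip
\textit{Step 3: $V$ is not empty.}
This is clear in case (1). In case (2) we may assume that the maps $f_i$ converge uniformly to a 1-Lipschitz map $f$. If $f(\Delta)$ had area zero, then almost every chord would miss $f_i(\Delta)$ for large $i$. Since $\#(\ell\cap f_i(\Delta))\leq e_i(\ell)+2$, the integral of this count over any compact set of chords would tend to $0$, contrary to $(*)$. So $f$ has a differential of rank $2$ at some interior point $z$. Let $P$ be the plane through $f(z)$ tangent to its image.

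The limit set is not contained in a circle, so some chord has a compact neighborhood $Y$ disjoint from $P$. Let $B$ be a small ball about $f(z)$. The composition of $f$ with radial projection from $y\in Y$ has an invertible differential at $z$, uniformly in $y$. So the image of a small circle about $z$ winds once around every point of a spherical disc whose radius does not depend on $y$. For large $i$ the same holds for $f_i$, with half that radius. Thus Step 2 applies, and $V\neq\emptyset$.

\smallskip
\textit{Step 4: $V$ is the interior of $C$.}
If not, $V$ lies on one side of a plane through an interior point of $C$. There are limit points strictly on the other side, so some chord has a compact neighborhood $Y$ disjoint from $\overline V$. Let $B$ be a closed ball in $V$. Since $\vol(B\setminus U_i)\to0$, Step 2 applies and gives a contradiction.
\end{proof}

\begin{proof}[Proof of Claim \ref{crofton}]
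By enlarging $A$ we may assume that $\delta$ is as small as we please. Below, $c$ denotes constants and $\mathcal L$ denotes compact sets of chords, all independent of $j$, $\delta$, $\Sigma$, $T$ and $U$. Sums and counts are over the $n$ cosets $g\in G_j\backslash G$. Put $e_g=\int_{g\mathcal L}e\,d\mu$. By (\ref{total}), $\sum_ge_g\leq c\delta n$.

Choose a compact convex body $K\subset\operatorname{int}C$ whose translates cover the preimage of $Z_j$, and a compact neighborhood $K'\subset\operatorname{int}C$ of $K$. Say that $g$ is \textit{full} if $\vol(gK'\setminus U)<\eta$. Here $\eta<\vol(K)/2$ is fixed so small that, when $g$ is full, at least half of the lines through any $y\in gK$ meet $U$ on both sides of $y$.

A point of $\ell\cap\Sigma$ with points of $U$ on both sides is neither the first nor the last point of $\ell\cap\Sigma$. So $\ell$ has at most $e(\ell)$ such points. For full $g$, therefore, $(*)$ gives $\area(\Sigma\cap gK)\leq ce_g$. The relative isoperimetric inequality in $K$ then gives $\vol(gK\setminus U)\leq ce_g$. For arbitrary $g$, both quantities are at most $c+ce_g$ by $(*)$. It remains to show that at most $c\delta n$ cosets fail to be full.

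If $g$ is full and some element of $gS$ is not, then $e_g$ is bounded below, by Lemma \ref{local}(1) applied to $K'\cup SK'$. So the set of full cosets has at most $c\delta n$ boundary edges in the Cayley graph of $G/G_j$. These graphs are expanders, so it is enough to show that at least half of the cosets are full.

Let $K_0$ be a compact neighborhood of a chord. There is $a_0>0$ such that $\area(\Sigma\cap gK_0)\geq a_0$ whenever $e_g$ is small. Every hyperbolic triangle lies in an ideal triangle. So its area outside a suitable disc of radius $\rho$ tends to $0$ uniformly as $\rho\to\infty$. For a triangle of $\Sigma$, call the image of the part inside this disc its \textit{core}. A non-empty core is a 1-Lipschitz image of the disc, by nearest point projection.

There are at most $8bn$ triangles. So we can fix $\rho$ such that, for all but $n/8$ cosets, the part of $\Sigma\cap gK_0$ outside the cores has area at most $a_0/2$. Each core meets a bounded number of translates of $K_0$. So we can then fix $J$ such that, for all but $n/8$ cosets, $gK_0$ meets at most $J$ lifted cores. Finally, when $\delta$ is small, $e_g$ is as small as we need for all but $n/8$ cosets. For every remaining coset some core of area at least $a_0/2J$ meets $gK_0$. By Lemma \ref{local}(2), applied to $K_0\cup K'$, that coset is full.
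\end{proof}

\section{CHOOSING THE CHORDS}

In this section we prove Claim \ref{chords}, so we assume that the Bernoulli shift has cost at most $1+b$. Give each element of $G$ two labels, all independent and uniform in $[0,1]$. A \textit{local rule} builds a structure on $G$ from the labels, measurably and equivariantly, in such a way that what appears at $g$ depends only on the labels within a bounded distance of $g$. The \textit{density} $\dens(Q)$ of an invariant random set $Q\subset G$ is the probability that $1\in Q$. The edge density of a graph is half the expected degree of $1$.

Labelling the cosets of $G_j$ independently and applying a local rule gives a $G_j$-invariant structure. As $j\to\infty$, the average over cosets of any bounded local quantity converges in probability to its expectation on $G$, by Chebyshev's inequality. The next lemma is a standard approximation (compare \cite{AN}, \cite{AW}).

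\begin{lemma}\label{graph}
For every $\theta>0$ there are $k$ and a local rule, using only the first labels, that gives a graph $\Psi$ on a subset of $G$ and a map $\pi$ from $G$ to its vertices with these properties.
\begin{itemize}
\item[(1)] The vertex density is at most $\theta$ and the edge density is at most $b+\theta$.
\item[(2)] For every labelling, edges have word length at most $k$ and $\pi$ moves points by at most $k$. Paths of at most $k$ edges join each vertex $v$ to $\pi(v)$, and join $\pi(g)$ to $\pi(g\sigma)$ for all $g\in G$ and $\sigma\in S$.
\end{itemize}
In particular $\Psi$ is always connected.
\end{lemma}

\begin{proof}
Let $\theta'$ be small. By (C1) there is a measurable equivariant connected graph with vertex density $\theta'$ and edge density at most $b+2\theta'$. Let $\pi(g)$ be a vertex nearest to $g$, chosen equivariantly. For large $k$ the following holds with probability greater than $1-\theta'$: the map $\pi$ moves $1$ and each $\sigma\in S$ by at most $k$, and the vertex $\pi(1)$ is joined to each $\pi(\sigma)$ by a path of at most $k$ edges of length at most $k$.

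Delete the longer edges, and approximate the finitely many events involved by events depending on finitely many labels. We get a local graph and a local map $\pi$ that moves points by at most $k$. The densities grow by at most $\theta'$, and the condition above fails with probability at most $2\theta'$. At each $g$ where it fails, add the vertices $\pi(g)$ and $\pi(g\sigma)$ and an edge between them for each $\sigma\in S$. Then join each vertex $v$ to $\pi(v)$. These additions have density $O(\theta')$, with a constant depending only on $S$. Finally enlarge $k$.
\end{proof}

\begin{lemma}\label{packing}
For each $L$ there is $p\geq1$ such that any $m$ chords in $C$ of length at most $L$, with feet in distinct translates of $D$, have their endpoints on at least $m/p$ walls.
\end{lemma}

\begin{proof}
Distinct walls are more than $4s$ apart. So the points of one wall within distance $L$ of another form a set of bounded diameter, and a pair of walls is joined by a bounded number of the chords. It remains to bound the number of pairs at distance at most $L$ in a finite set of walls by a constant times the number of walls.

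View the walls from a point of $\operatorname{int}C$, and take one whose disc at infinity has the smallest visual radius $\rho$. Its $L$-neighborhood has visual diameter at most $c(L)\rho$. The discs of the walls meeting this neighborhood are disjoint, have radius at least $\rho$, and come within $c(L)\rho$ of the smallest disc. So their number is bounded. Remove the chosen wall and use induction.
\end{proof}

We also need the following result. It applies to $G$ because linear groups are exact (\cite{GHW}).

\begin{thm}[Fr\k{a}czyk, {\cite[Theorem 1.9]{Fr}}]
Let $G$ be an exact group, $F\subset G$ finite and $\varepsilon>0$. There is $\delta_0>0$ such that every factor of iid subset $Q\subset G$ of density at most $\delta_0$ has an invariant coupling with a subset $Q_0\subset Q$ for which $\dens(Q_0)\leq\varepsilon\dens(Q)$ and all components of $Q\setminus Q_0$ in the Cayley graph of $(G,F)$ are finite.
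\end{thm}

\begin{proof}[Proof of Claim \ref{chords}]
We first choose the constants, in the following order.
\begin{itemize}
\item[(i)] Let $c_1$ bound the number of translates of $D$ meeting a disc of radius $4$ in a wall, and put $\Lambda=2c_1A'$.
\item[(ii)] Choose $L$ such that the chords with foot in $D$ and length greater than $L$ have measure at most $1/2\Lambda$. Take $p$ from Lemma \ref{packing}, and put $R_1=2+512\pi bp^2A'$.
\item[(iii)] Choose a finite symmetric $F\subset G$ such that $g^{-1}g'\in F$ whenever $d(gD,g'D)\leq2R_1+4L$. Choose $\varepsilon>0$ with $(1-\varepsilon)/4p-\varepsilon|F|\geq1/8p$.
\item[(iv)] Take $\delta_0$ from Fr\k{a}czyk's theorem, and choose $0<\delta<2\pi b$ with $\Lambda\delta\leq\delta_0$.
\item[(v)] Choose $L_0\geq L$ such that the chords with foot in $D$ and length greater than $L_0$ have measure at most $\delta$. Put $L_1=L_0+1$.
\end{itemize}

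Given $\theta$, apply Lemma \ref{graph} with $\theta/6$. Fix $o\in\operatorname{int}C$, place each vertex $g$ at $go$, and make the edges geodesic. Let $K\subset\operatorname{int}C$ be a compact set with non-empty interior that contains the points at distance $s$ from $\partial C$ lying over $D$. Let $H_g$ be the convex hull of the ball of radius $m$ in $\Psi$ about $\pi(g)$.

If $m$ is large, then $H_g\supset gK$ for every $g$ and every labelling. Indeed, $H_g$ contains a point within a fixed distance of $gho$ for every $h$ in a word ball whose radius grows with $m$. Moreover every half-space meeting $K$ contains points $ho$ arbitrarily far from its boundary, and by compactness finitely many $h$ serve for all these half-spaces. Fix such an $m$.

Let $X_t$ be the union of those $H_g$ for which the second label of $g$ is at most $t$. Call a chord \textit{free} if it has length at most $L_0$ and misses $X_t$. The expected measure of the free chords with foot in $D$ is continuous in $t$, since only finitely many $H_g$ can meet such chords. It exceeds $\delta$ at $t=0$ and is $0$ at $t=1$. Fix $t$ so that it equals $\delta$.

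For large $j$, choose a labelling of the cosets of $G_j$ for which the finitely many local averages used below are close to their expectations. Let $X$ be the image of $X_t$ in $M_j$. Then (b) holds by (v). The graph $G_j\backslash\Psi$ is connected and its fundamental group maps onto $G_j$, because $\Psi$ is connected. At each vertex the directions to the other points of its $G_j$-orbit lie in no closed hemisphere, since the vertex is interior to $C$. By Carath\'eodory's theorem we can add at most four geodesic loops there whose directions meet every closed hemisphere. The resulting graph $\Gamma$ satisfies (a).

It remains to find enough free chords with separated feet. A small perturbation will then make them embedded, disjoint from each other and from $\Gamma$, and still disjoint from $X$. Let $Q'$ be the set of $g$ such that some free chord has its foot in $gD$, and let $Q\subset Q'$ be the set where such a chord can be found with length at most $L$. Both are given by local rules.

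\smallskip
\textit{Case 1: $\dens(Q')\geq\Lambda\delta$.}
There are at least $\Lambda\delta n/2$ free chords in $M_j$ with feet in distinct translates of $D$. A greedy choice gives at least $\Lambda\delta n/2c_1=A'\delta n$ of them with feet more than $4$ apart. So (c) holds with $R=2$.

\smallskip
\textit{Case 2: $\dens(Q')<\Lambda\delta$.}
By (ii) we have $\delta\leq4\pi b\dens(Q)+\dens(Q')/2\Lambda$, so
$$\frac{\delta}{8\pi b}\leq\dens(Q)\leq\delta_0.$$
Only finitely many patterns of hulls occur near a given point. So a local rule can choose, for each $g\in Q$, a free chord $\ell_g$ of length at most $L$ with foot in $gD$. Its reverse is also free, and we call the feet of $\ell_g$ and of its reverse the two feet of $g$. Such a foot is \textit{isolated} if at most $4p$ feet of elements of $Q$, itself included, lie within distance $2R_1$ of it on its wall.

Take $Q_0$ from Fr\k{a}czyk's theorem, coupled with the labels conditionally independently given $Q$. Consider a component of $Q\setminus Q_0$ with $q$ elements. By Lemma \ref{packing} its $2q$ feet lie on at least $q/p$ walls. At most $q/2p$ walls carry more than $4p$ of these feet. So at least $q/2p$ walls carry between $1$ and $4p$ of them, and at least $q/4p$ elements $g$ of the component have a foot on such a wall. By the choice of $F$, that foot is isolated unless $gF$ meets $Q_0$. Averaging over finite components by the mass transport principle, we see that the elements of $Q$ with an isolated foot have density at least
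$$\Big(\frac{1-\varepsilon}{4p}-\varepsilon|F|\Big)\dens(Q)\geq\frac{\delta}{64\pi bp}.$$

Having an isolated foot is a local property, which does not refer to $Q_0$. So in $M_j$ at least $\delta n/128\pi bp$ cosets have one. Choose one isolated foot for each, and orient the chord accordingly. A greedy choice now gives at least
$$\frac{\delta n}{512\pi bp^2}\geq\frac{A'\delta n}{R_1-1}$$
free chords whose feet are more than $2R_1$ apart. So (c) holds with $R=R_1$.
\end{proof}

\section{FINAL REMARKS}

For convex cocompact groups the condition in Theorem \ref{main} can be read from the limit set. If all final pieces in section 3 are balls, the limit set has conformal dimension at most $1$ by \cite{CM}. An acylindrical subgroup has a Sierpi\'nski carpet as its limit set, and this has conformal dimension greater than $1$ by \cite{Ma}. So a torsion free convex cocompact Kleinian group of infinite covolume has fixed price exactly when its limit set has conformal dimension at most $1$.

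The boundary in Theorem \ref{acyl} has to be compact. Give a right-angled ideal polyhedron the checkerboard coloring used in \cite{Gi}. The reflections in the black faces generate a virtually free group. A free subgroup of finite index has a convex core of finite volume whose boundary, made of white faces, is totally geodesic. Yet this group has fixed price. Here distinct walls are asymptotic, and Lemma \ref{packing} fails.

Our answer to Question \ref{which} does not cover lattices, since the argument needs chords. Nor does it produce two co-final towers of normal subgroups with different rank gradients, because the action of larger cost is the Bernoulli shift. This leaves the following problem.

\begin{question}
Does every acylindrical group $G$ have a co-final tower of normal subgroups with rank gradient greater than $-\chi(G)$? Is this true of every co-final tower of normal subgroups whose quotients are expanders?
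\end{question}

Claims \ref{wrap} and \ref{crofton} hold for arbitrary generating graphs in expanding covers. What is missing is Case 2 of Claim \ref{chords}, which is where we used that the graph comes from a local rule.

\end{document}
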